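\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[Theo]{Definition}
\newtheorem{rema}[Theo]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rot}{curl}

\title{A Yudovich theorem for the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weak solutions with bounded vorticity for the three-dimensional incompressible Euler equations, without any symmetry. Because of vortex stretching, boundedness alone does not persist. We prove local existence and uniqueness when the bounded vorticity has a little regularity in a single direction, namely its own. This covers every bounded vorticity with H\"older continuous direction, and in particular vortex tubes with arbitrary measurable cross-section. The velocity need not be Lipschitz. The same lifespan and bounds hold for the Navier--Stokes equations, uniformly in the viscosity, and the vorticity converges strongly in the inviscid limit.

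By perturbing a stationary patch on the torus, we also show that no modulus of continuity weaker than all H\"older moduli is sufficient, and that our lifespan has the optimal order in the H\"older exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider a homogeneous incompressible fluid filling the space $D=\RR^3$ or the torus $D=\TT^3=(\RR/2\mathbb Z)^3$. Its velocity $v$ and pressure $p$ satisfy
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v-\nu\Delta v+\nabla p=0,\qquad t>0,\ x\in D,\\
\Div v=0,\\
v_{|t=0}=v_0.
\end{array}\right.
\end{equation}
These are the Euler equations when $\nu=0$ and the Navier--Stokes equations when $\nu>0$. The vorticity $\omega=\rot v$ obeys
\begin{equation}\label{vort}
\partial_t\omega+v\cdot\nabla\omega-\nu\Delta\omega=\omega\cdot\nabla v .
\end{equation}
For $\nu=0$ this is Helmholtz's law: vortex lines move with the fluid, and the vorticity grows when they are stretched.

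The local theory of the Euler equations goes back to Lichtenstein and G\"unther, who treated H\"older continuous vorticities; see \cite{Ch,MB}. It reaches the endpoint $v_0\in B^1_{\infty,1}$ \cite{PP} and fails for $v_0\in C^1$ \cite{BL,EM}. It rests on a Lipschitz bound for the velocity. In the plane the right-hand side of \eqref{vort} vanishes, and Yudovich \cite{Y} was able to do without this bound: he proved existence and uniqueness for bounded vorticities, whose velocity is only log-Lipschitz. The inviscid limit also holds in his class \cite{Ch2,CDE}.

We call $v$ a \emph{Yudovich solution} of \eqref{NS} on $[0,T]$ if it is a weak solution with
$$
v\in C([0,T];L^2(D))\cap L^\infty([0,T];H^1(D)),\qquad \omega\in L^\infty([0,T]\times D).
$$
Yudovich's proof of uniqueness works in any dimension. The difficulty in three dimensions is existence. The matrix $\nabla v$ is a singular integral of $\omega$, so the stretching term has no reason to be bounded, and Elgindi and Masmoudi \cite{EM} showed that a bounded vorticity can become unbounded. To our knowledge, the existence results for discontinuous bounded vorticities are of two kinds.
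\begin{itemize}
\item \emph{Symmetric flows.} These include helical flows without swirl \cite{ET} and axisymmetric flows without swirl \cite{UY,D2}. The latter need a condition at the axis, which is sharp in the Lorentz scale \cite{BaC}. Singular patches with octahedral symmetry are treated in \cite{EJ}.
\item \emph{Striated flows.} Following Chemin's work on planar patches \cite{Ch}, one assumes that $\omega_0$ is regular along a family of vector fields of rank at least \emph{two} at every point. This was done by Gamblin and Saint Raymond \cite{GS}, Serfati \cite{S} and Danchin \cite{D1}; see also \cite{BK}. The model case is a patch with smooth boundary. The rank condition makes the velocity Lipschitz.
\end{itemize}
Thus the feature that distinguishes Yudovich's theorem, a well-posed evolution with non-Lipschitz velocity, has been available in three dimensions only under symmetry. A curved vortex tube whose cross-section has a corner is already outside both theories. Our aim is to remove this restriction.

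Our starting point is Hmidi's paper \cite{H} on planar ideal magnetohydrodynamics. There too, a quadratic term made of singular integrals obstructs the $L^\infty$ estimate. Hmidi measures co-normal regularity along one vector field which the system itself freezes into the fluid, the magnetic field, and he rewrites the quadratic term with derivatives along that field. In \eqref{vort} the frozen field is $\omega$, and the quadratic term is the derivative of $v$ along it. One direction cannot give a Lipschitz bound in three dimensions. We shall see that it does control the stretching, and that this control propagates.

The simplest condition of this type is the coherence condition
\begin{equation}\label{coh}
|\omega(x)\times\omega(y)|\le K\,\mu(|x-y|)\qquad\hbox{for a.e. }(x,y),
\end{equation}
where $\mu$ is a modulus of continuity. By this we mean a continuous, nondecreasing, concave function with $\mu(0)=0$ and $\mu(1)=1$. Condition \eqref{coh} holds for a bounded vorticity whose direction has modulus $\mu$, however irregular its amplitude. Constantin and Fefferman \cite{CF} discovered that coherence depletes the stretching; see also \cite{CFM,BB}. Those results are continuation criteria, in which coherence is assumed throughout the evolution of a smooth solution. Its propagation is examined in \cite{Gr} for a critical concentration scenario of viscous flows. Here we impose it only on the initial data.

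We first determine what can be hoped for.

\begin{Theo}\label{thm0}
Let $D=\TT^3$, $\nu=0$, and let $\mu$ be a modulus of continuity. There is a divergence-free $v_0$ with $\|v_0\|_{L^2}+\|\omega_0\|_{L^\infty}\le C$, whose vorticity satisfies \eqref{coh} with $K=C$, where $C$ is an absolute constant, such that the following holds. If \eqref{NS} has a Yudovich solution on $[0,T]$, with $0<T\le1$, then $\mu(r)=O(r^{1-e^{-T}})$ as $r\to0$. In particular:
\begin{enumerate}
\item if $\mu(r)$ is not $O(r^\gamma)$ for any $\gamma>0$, there is no Yudovich solution on any time interval;
\item if $\mu(r)=r^\alpha$ with $0<\alpha\le\frac12$, there is no Yudovich solution on $[0,2\alpha]$.
\end{enumerate}
\end{Theo}

So Dini continuity of the direction is not enough. Our main result says that any H\"older modulus is enough. It is a special case of Theorem \ref{thm2} below.

\begin{Theo}\label{thm1}
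There are absolute constants $c,\kappa,C>0$ with the following property. Let $D=\RR^3$ or $\TT^3$, and let $0<\alpha\le\frac12$, $M>0$, $\Lambda\ge2$. Let $v_0\in H^1(D)$ be divergence-free, with $\|v_0\|_{L^2}+\|\omega_0\|_{L^\infty}\le M$ and
\begin{equation}\label{coh0}
|\omega_0(x)\times\omega_0(y)|\le\Lambda M^2|x-y|^\alpha\qquad\hbox{for a.e. }(x,y).
\end{equation}
Set
\begin{equation}\label{time}
T=\frac{c\,\alpha}{M\log\Lambda},\qquad \alpha_t=\alpha-\kappa Mt,
\end{equation}
so that $\alpha_t\ge\alpha/2$ on $[0,T]$.
\begin{enumerate}
\item For every $\nu\ge0$, the system \eqref{NS} has a unique Yudovich solution $v^\nu$ on $[0,T]$. For each $t\in[0,T]$ it satisfies $\|\omega^\nu(t)\|_{L^\infty}\le2M$ and
\begin{equation}\label{coht}
|\omega^\nu(t,x)\times\omega^\nu(t,y)|\le C\Lambda M^2\big(\nu t+|x-y|^2\big)^{\alpha_t/2}\qquad\hbox{for a.e. }(x,y).
\end{equation}
\item As $\nu\to0$, $v^\nu\to v^0$ in $C([0,T];H^1)$ and $\nu\int_0^T\|\nabla\omega^\nu\|_{L^2}^2dt\to0$.
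\end{enumerate}
\end{Theo}

\begin{rema}
Condition \eqref{coh0} holds for some $\Lambda$ whenever $\omega_0=fX$, with $f\in L^\infty$ and $X$ a bounded H\"older continuous vector field. The choice $f=1$ gives the classical data, and $X=e_3$ on the torus gives Yudovich's planar data. Next let $X$ be divergence-free and let $f$ be any bounded, compactly supported first integral of $X$. If $f$ is a characteristic function, $\omega_0$ is a vortex tube of any shape, possibly knotted, whose cross-section is only measurable.
\end{rema}

\begin{rema}
By Theorem \ref{thm0}, on the torus all data satisfying \eqref{coh} generate a Yudovich solution if and only if $\mu(r)=O(r^\gamma)$ for some $\gamma>0$. Moreover the result cannot be global in time, and $T$ has the optimal order in $\alpha$. The data of Theorem \ref{thm0} also show that the velocity in Theorem \ref{thm1} need not be Lipschitz.
\end{rema}

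\begin{rema}
For fixed $\nu>0$, local existence is classical. The content of the theorem in that case is that the lifespan and the bounds do not depend on $\nu$. Part (2) is a three-dimensional counterpart of the theorem of Constantin, Drivas and Elgindi \cite{CDE}.
\end{rema}

\begin{rema}
Theorem \ref{thm2} allows striated data with no rank condition, provided that the vorticity lies in the span of the family; see Lemma \ref{adm}. It does not contain the patches of \cite{GS} whose vorticity crosses the interface, nor the endpoint result of \cite{PP}.
\end{rema}

{\bf Outline of the proof.}
The natural analogue of the co-normal derivative of \cite{H} is $\omega\cdot\nabla\omega$. It is not suitable here, since $\omega$ is discontinuous and this quantity sees nothing across the vortex lines. We freeze the direction at one point and differentiate at another, setting
\begin{equation}\label{Psi}
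\Psi(s,x,y)=\omega(x)\cdot\nabla e^{s\Delta}\omega(y),\qquad s>0 .
\end{equation}
Boundedness of $\omega$ gives $|\Psi|\lesssim s^{-1/2}$. We ask for a gain of $s^{\alpha/2}$ when $|x-y|\le\sqrt s$, and we let it deteriorate linearly farther away. This is a two-microlocal condition in the sense of Bony \cite{Bo}. It follows from \eqref{coh0}, it survives mollification, and it makes $\omega\cdot\nabla v$ bounded.

Because $\omega$ is frozen, $\Psi$ solves a transport equation in $(x,y)$ whose source involves only increments of $v$ and of $\omega(x)\cdot\nabla v$. The lack of a Lipschitz bound costs a factor $\log(1/s)$, which we absorb by letting the exponent decrease in time, as in Bahouri and Chemin \cite{BC}. The viscosity in $y$ acts as a drift in $s$, and this drift compensates the diffusion in $x$. A single barrier therefore works for all $\nu\ge0$. The first-contact argument is in the spirit of \cite{KNV}.

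Section \ref{tools} collects the basic tools. In Section \ref{fields} we give examples of admissible vorticities and estimate the stretching. Section \ref{two} contains the equation for $\Psi$ and some weak estimates. Theorem \ref{thm0} is proved in Section \ref{stat}. In Section \ref{gen} we state and prove the general theorem, using a commutator estimate which is established in Section \ref{comm}.

\section{Basic tools}\label{tools}

We use the following notation.
\begin{itemize}
\item Functions on $\TT^3$ are viewed as periodic functions on $\RR^3$. The points $x,y,z$ range over $\RR^3$, while Lebesgue and Sobolev norms are taken over $D$.
\item $C$ is an absolute constant and $A\lesssim B$ means $A\le CB$. In particular $C$ does not depend on $\alpha$ or $\nu$. Constants $C_0$ may depend on the data.
\item $G_s$ is the kernel of $e^{s\Delta}$ on $\RR^3$, $H^\infty=\bigcap_mH^m$, and $\Div(f\otimes g)=\sum_k\partial_k(f^kg)$.
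\end{itemize}

\subsection{Function spaces}
Let $(\Delta_j)_{j\ge-1}$ be the inhomogeneous Littlewood--Paley blocks and $S_q=\sum_{j<q}\Delta_j$; see \cite{BCD}. The space $C^\alpha$ consists of bounded H\"older functions, and $C^{\alpha-1}=B^{\alpha-1}_{\infty,\infty}$.

\begin{lem}\label{LL}
Let $v$ be divergence-free with $\|v\|_{L^2}+\|\omega\|_{L^\infty}\le M$. Then $\|v\|_{L^\infty}\lesssim M$, and for all $q\ge0$,
\begin{gather}
\|v-S_qv\|_{L^\infty}\lesssim M2^{-q},\qquad \|\nabla S_qv\|_{L^\infty}\lesssim M(q+1),\qquad\|\nabla^2S_qv\|_{L^\infty}\lesssim M2^q,\label{LL1}\\
|v(z)-v(y)|\lesssim M(q+1)\big(2^{-q}+|z-y|\big).\label{LL2}
\end{gather}
\end{lem}

\begin{proof}
For $k=0,1,2$ we have $\|\nabla^k\Delta_jv\|_{L^\infty}\lesssim M2^{j(k-1)}$. This follows from the Biot--Savart law if $j\ge0$, and from Bernstein's inequality if $j=-1$. Summing gives the bound on $v$ and \eqref{LL1}. Writing $v=S_qv+(v-S_qv)$ gives \eqref{LL2}.
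\end{proof}

\begin{defi}
Let $0<\alpha\le\frac12$ and $\omega\in L^\infty$. We denote by $[\omega]_\alpha\in[0,\infty]$ the smallest $A$ such that, for a.e. $x$, all $y$ and all $s>0$,
\begin{equation}\label{class}
\big|\omega(x)\cdot\nabla e^{s\Delta}\omega(y)\big|\le A\,s^{\frac\alpha2-1}\big(s+|x-y|^2\big)^{\frac12}.
\end{equation}
\end{defi}

The quantity $[\omega]_\alpha$ is quadratic in $\omega$. Only small $s$ matter, because
\begin{equation}\label{triv}
|\Psi(s,x,y)|\lesssim s^{-\frac12}\|\omega\|_{L^\infty}^2,
\end{equation}
so that \eqref{class} holds for $s\ge1$ with $A=C\|\omega\|_{L^\infty}^2$.

\subsection{Transport equations}
We write $\sigma=\omega\cdot\nabla v$ for the stretching term. The following facts are classical \cite{BKM}, \cite[Chapter 3]{MB}. The last inequality is the maximum principle for \eqref{vort}.

\begin{prop}\label{classical}
Let $\nu\ge0$ and let $v_0\in H^\infty$ be divergence-free. Then \eqref{NS} has a maximal solution $v\in C^\infty([0,T^\star);H^\infty)$. If $T^\star<\infty$, then $\int_0^{T^\star}\|\omega\|_{L^\infty}dt=\infty$. Moreover,
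$$
\|v(t)\|_{L^2}\le\|v_0\|_{L^2},\qquad \|\omega(t)\|_{L^\infty}\le\|\omega_0\|_{L^\infty}+\int_0^t\|\sigma(\tau)\|_{L^\infty}d\tau .
$$
\end{prop}

\section{Vector fields regular in their own direction}\label{fields}

\subsection{Admissible vorticities}

\begin{lem}\label{adm}
Let $0<\alpha\le\frac12$ and let $\omega\in L^\infty$ be divergence-free.
\begin{enumerate}
\item If $|\omega(x)\times\omega(y)|\le K|x-y|^\alpha$ a.e., then $[\omega]_\alpha\lesssim K$.
\item If $\omega=\sum_{i=1}^mf_iX_i$ with $f_i\in L^\infty$, $X_i\in C^\alpha$ and $\Div(X_i\otimes\omega)\in C^{\alpha-1}$, then $[\omega]_\alpha<\infty$.
\item For every $\EE>0$ we have $[e^{\EE\Delta}\omega]_\alpha\le3[\omega]_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
We shall use the inequality
\begin{equation}\label{gauss}
\int|\nabla G_s(y-z)|\,|z-x|^\alpha dz\lesssim s^{-\frac12}(\sqrt s+|x-y|)^\alpha\lesssim s^{\frac\alpha2-1}(s+|x-y|^2)^{\frac12}.
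\end{equation}

{\bf(1)} For a constant vector $\xi$ we have $\xi\cdot\nabla\omega=\rot(\omega\times\xi)$, since $\Div\omega=0$. Hence
$$
\Psi(s,x,y)=\int\nabla G_s(y-z)\times\big(\omega(z)\times\omega(x)\big)dz,
$$
and we apply \eqref{gauss}.

{\bf(2)} By \eqref{triv} we may assume $s\le1$. For fixed $x$,
$$
X_i(x)\cdot\nabla e^{s\Delta}\omega=e^{s\Delta}\Div(X_i\otimes\omega)+e^{s\Delta}\Div\big((X_i(x)-X_i)\otimes\omega\big).
$$
The first term is $O(s^{(\alpha-1)/2})$ in $L^\infty$, and the second is controlled by \eqref{gauss}. Multiply by $f_i(x)$ and sum over $i$.

{\bf(3)} The function \eqref{Psi} associated with $e^{\EE\Delta}\omega$ is $\int G_\EE(x-z)\Psi(s+\EE,z,y)dz$. Since $\int G_\EE(z)|z|^2dz=6\EE$, Jensen's inequality bounds it by
$$
[\omega]_\alpha(s+\EE)^{\frac\alpha2-1}\big(s+7\EE+|x-y|^2\big)^{\frac12}\le\sqrt7\,[\omega]_\alpha(s+\EE)^{\frac\alpha2-1}\big(s+\EE+|x-y|^2\big)^{\frac12}.
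$$
The right-hand side of \eqref{class} decreases with $s$, which gives the result.
\end{proof}

\subsection{Depletion of the stretching}
For fixed $x$ we introduce the divergence-free vector field
$$
w_x(z)=\omega(x)\cdot\nabla v(z).
$$
Then $\sigma(x)=w_x(x)$ and $\Psi(s,x,\cdot)=\rot e^{s\Delta}w_x$. The next lemma says that $w_x$ behaves like a H\"older function at the point $x$.

\begin{lem}\label{depl}
Let $v\in H^1$ be divergence-free and $0<\beta\le\frac12$. Assume that
$$
\|v\|_{L^2}+\|\omega\|_{L^\infty}\le M,\qquad[\omega]_\beta\le A,\qquad A\ge M^2 .
$$
Then for a.e. $x$ (every $x$ if $v\in H^\infty$), all $z$ and all $j,q\ge0$,
\begin{align}
|\Delta_jw_x(z)|+2^{2j}|\Delta^{-1}\Delta_jw_x(z)|&\lesssim A\,2^{j(1-\beta)}\big(2^{-j}+|z-x|\big),\label{d1}\\
|S_qw_x(z)-S_qw_x(x)|&\lesssim A\,2^{q(1-\beta)}|z-x|,\label{d2}\\
|\sigma(x)-S_qw_x(x)|&\lesssim\beta^{-1}A\,2^{-q\beta},\label{d3}\\
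|\sigma(x)|&\lesssim\beta^{-1}M^2\log(2A/M^2).\label{d4}
\end{align}
\end{lem}

\begin{proof}
Take $s=4^{-j}$. Since $\Div w_x=0$,
$$
\Delta_jw_x=(-\Delta)^{-1}\rot\,e^{-s\Delta}\Delta_j\Psi(s,x,\cdot)=2^{-j}\,\big(2^{3j}h(2^j\cdot)\big)\star\Psi(s,x,\cdot),
$$
where $h$ is a fixed matrix of Schwartz functions. The same formula holds, with other Schwartz kernels, for $2^{-j}\nabla\Delta_jw_x$ and $2^{2j}\Delta^{-1}\Delta_jw_x$. As $|\Psi(s,x,y)|\le A2^{j(2-\beta)}(2^{-j}+|x-y|)$, we obtain \eqref{d1}, together with the same bound for $2^{-j}\nabla\Delta_jw_x$. The bounds on $\Delta_jw_x$ and its gradient also hold for $j=-1$, because both are then $O(M^2)$.

It follows that
$$
|\Delta_jw_x(z)-\Delta_jw_x(x)|\lesssim A2^{j(1-\beta)}|z-x|,\qquad j\ge-1 .
$$
Indeed, we use the gradient bound if $2^j|z-x|\le1$, and we bound the two terms separately otherwise. Summing over $j<q$ gives \eqref{d2}, since $1-\beta\ge\frac12$.

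By \eqref{d1}, $|\Delta_jw_x(x)|\lesssim A2^{-j\beta}$. Moreover $\nabla S_qv\to\nabla v$ a.e. along a subsequence, and everywhere if $v\in H^\infty$. Summing over $j\ge q$ gives \eqref{d3}. Finally $|S_qw_x(x)|\lesssim M^2(q+1)$ by \eqref{LL1}. We get \eqref{d4} by taking in \eqref{d3} the smallest $q\ge0$ with $2^{q\beta}\ge A/M^2$.
\end{proof}

\section{Two-point formulation}\label{two}

Let $v$ be a smooth solution of \eqref{NS}, so that $\Psi$ and $w_x$ now depend on time. We set
\begin{align*}
\mathcal L&=\partial_t+v(t,x)\cdot\nabla_x+v(t,y)\cdot\nabla_y-\nu\Delta_x-\nu\partial_s,\\
\mathcal B_s(f,g)&=e^{s\Delta}\rot\Div(f\otimes g+g\otimes f).
\end{align*}
The bilinear map $\mathcal B_s$ is symmetric. If $\xi$ is constant and $g$ is divergence-free, then
\begin{equation}\label{Bconst}
\mathcal B_s(\xi,g)=\xi\cdot\nabla e^{s\Delta}\rot g .
\end{equation}
The following identity replaces the commutation of a frozen field with the material derivative.

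\begin{lem}\label{ident}
At any point $(t,s,x,y)$, and for any $\xi\in\RR^3$,
\begin{equation}\label{master}
\mathcal L\Psi=(\sigma(x)-\xi)\cdot\nabla e^{s\Delta}\omega(y)-\mathcal B_s\big(v-v(y),\,w_x-\xi\big)(y).
\end{equation}
In the last term $v(y)$ is treated as a constant vector.
\end{lem}

\begin{proof}
We have
$$
(\partial_t+v\cdot\nabla-\nu\Delta)\omega=\sigma,\qquad(\partial_t-\nu\partial_s)e^{s\Delta}\omega=-\tfrac12\mathcal B_s(v,v).
$$
Use the first equation at $x$. Differentiate the second in the constant direction $\omega(t,x)$ and use it at $y$. This gives
$$
\mathcal L\Psi=\sigma(x)\cdot\nabla e^{s\Delta}\omega(y)-\mathcal B_s(v,w_x)(y)+v(y)\cdot\nabla_y\Psi .
$$
By \eqref{Bconst}, $v(y)\cdot\nabla_y\Psi=\mathcal B_s(v(y),w_x)(y)$ and $\mathcal B_s(v-v(y),\xi)=\xi\cdot\nabla e^{s\Delta}\omega$. The identity follows.
\end{proof}

\subsection{Weak estimates}
The next two statements are standard. The first is Yudovich's stability estimate \cite{Y,Ch2}.

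\begin{prop}\label{stab}
Let $v_1,v_2$ be Yudovich solutions on $[0,T]$ with viscosities $\nu_1,\nu_2\ge0$, and assume $\|v_i(t)\|_{H^1}+\|\omega_i(t)\|_{L^\infty}\le L$. Set
$$
\eta(t)=L^{-2}\|v_1(t)-v_2(t)\|_{L^2}^2+L^{-1}|\nu_1-\nu_2| .
$$
If $\eta(0)^{\exp(-CLT)}\le e^{-2}$, then $\eta(t)\le\eta(0)^{\exp(-CLt)}$ on $[0,T]$. In particular, Yudovich solutions are unique.
\end{prop}

\begin{proof}
The difference $u=v_1-v_2$ lies in $L^\infty_tH^1$ and $\partial_tu\in L^\infty_tH^{-1}$, so the energy estimate is justified. For $2\le m<\infty$ it gives
$$
\frac d{dt}\|u\|_{L^2}^2\le2\|\nabla v_2\|_{L^m}\|u\|_{L^\infty}^{\frac2m}\|u\|_{L^2}^{2-\frac2m}+4L^2|\nu_1-\nu_2| .
$$
We have $\|\nabla v_2\|_{L^m}\lesssim mL$ by the Calder\'on--Zygmund inequality, and $\|u\|_{L^\infty}\lesssim L$. Thus $\eta'\lesssim mL\eta^{1-1/m}+L\eta$. While $0<\eta\le e^{-2}$, the choice $m=\log(1/\eta)$ gives $\eta'\lesssim L\eta\log(1/\eta)$. Osgood's lemma concludes the proof.
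\end{proof}

\begin{prop}\label{enst}
A Yudovich solution belongs to $C([0,T];H^1)$ and satisfies
\begin{equation}\label{bal}
\|\omega(t)\|_{L^2}^2+2\nu\int_0^t\|\nabla\omega\|_{L^2}^2d\tau=\|\omega_0\|_{L^2}^2+2\int_0^t\!\!\int_D\omega\cdot\sigma\,dx\,d\tau,
\end{equation}
where the viscous term is omitted if $\nu=0$. Consequently $\|\omega(t)\|_{L^2}\le\|\omega_0\|_{L^2}\exp\big(\int_0^t\|\omega\|_{L^\infty}d\tau\big)$.
\end{prop}

\begin{proof}
Equation \eqref{vort} holds in the sense of distributions, with $\sigma\in L^\infty_tL^2$. If $\nu>0$, it is a heat equation with source in $L^\infty_tH^{-1}$. Then $\omega\in C_tL^2\cap L^2_tH^1$, and we may test the equation with $\omega$. If $\nu=0$, we mollify it. Since $\nabla v$ and $\omega$ lie in $L^\infty_tL^4$, the commutator between the mollifier and $v\cdot\nabla$, applied to $\omega$, tends to zero in $L^1_tL^2$ by the lemma of DiPerna and Lions \cite[Lemma II.1]{DL}. The mollified vorticities therefore converge in $C_tL^2$, and \eqref{bal} follows. The last assertion uses $\|\nabla v\|_{L^2}=\|\omega\|_{L^2}$.
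\end{proof}

\section{Perturbations of a stationary patch}\label{stat}

We prove Theorem \ref{thm0} by adding a third velocity component to the stationary patch of Bahouri and Chemin \cite{BC}. This is the mechanism used by Elgindi and Masmoudi \cite{EM}. The additional point is to choose the third component so that the vorticity is coherent. In this section $x=(x_1,x_2)$.

\subsection{The stationary flow}
Let $\psi$ solve $-\Delta\psi=\frac\pi2$ in $(0,1)^2$ with zero boundary values, and extend it to a function which is odd and $2$-periodic in each variable. The planar field $\bar v=(\partial_2\psi,-\partial_1\psi)$ has vorticity
$$
\bar\omega=\tfrac\pi2\operatorname{sgn}(\sin\pi x_1)\operatorname{sgn}(\sin\pi x_2).
$$
It is log-Lipschitz and tangent to the lines $\{x_i\in\mathbb Z\}$. Hence it is a stationary solution of the Euler equations, and its flow preserves these lines.

\begin{lem}\label{traj}
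For small $r>0$, the trajectory $\gamma$ of $\bar v$ starting at $(r,r)$ satisfies $0<\gamma_2(t)\lesssim r^{2-e^{-t}}$ for $0\le t\le1$.
\end{lem}

\begin{proof}
Write $z=x_1+ix_2$. In the first quadrant, the function $\Phi=-\frac12\operatorname{Im}(z^2\log z)-\frac\pi4x_2^2$ solves $-\Delta\Phi=\frac\pi2$, and it vanishes on both axes. By odd reflection, $\psi-\Phi$ extends to a harmonic function in $(-1,1)^2$ which is odd in $x_2$. Thus $\partial_1(\psi-\Phi)=O(x_2)$ in $(0,\frac12)^2$. Also
$$
\partial_1\Phi=-x_2\log|x|-x_1\arg z-\tfrac12x_2,\qquad0\le x_1\arg z\le x_2 .
$$
Since $\psi$ is symmetric in $(x_1,x_2)$, we obtain in $(0,\frac12)^2$
$$
\bar v^1=x_1\Big(\log\frac1{|x|}+O(1)\Big),\qquad\bar v^2=-x_2\Big(\log\frac1{|x|}+O(1)\Big).
$$
Choose $\delta$ so that both brackets are positive in $(0,\delta)^2$. While $\gamma$ stays in this square, $\gamma_2\le r\le\gamma_1$. Hence $\ell=\log(1/\gamma_1)$ satisfies $\ell'=-\ell+O(1)$, and
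$$
\ell(t)=e^{-t}\log(1/r)+O(1).
$$
For small $r$ this keeps $\gamma$ in the square up to time $1$. Finally $(\log(\gamma_1\gamma_2))'=O(1)$, so that $\gamma_2\lesssim r^2/\gamma_1\lesssim r^{2-e^{-t}}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm0}}
Let $r_n=4^{-n}$, and fix $\zeta\in C_c^\infty(\{|x|<\frac12\})$ with $\zeta(0)=1$. Let $\theta_0$ be the $2$-periodic extension of
$$
\sum_{n\ge1}r_n\,\mu(r_n)\,\zeta\Big(\frac{x-(r_n,r_n)}{r_n}\Big),
$$
and set $v_0=(\bar v,\theta_0)$. The terms of this sum have disjoint supports in $(0,1)^2$. The gradient of the $n$-th term has increments at most $C\mu(r_n)\min(1,|x-y|/r_n)$, and this is at most $C\mu(|x-y|)$ by concavity. At most two terms contribute to any increment of $\nabla\theta_0$. Therefore
$$
X=\big(\partial_2\theta_0,-\partial_1\theta_0,\tfrac\pi2\big)
$$
is bounded by $C$ and has modulus $C\mu$. As $\bar\omega>0$ wherever $\nabla\theta_0\ne0$, we have $\omega_0=\operatorname{sgn}(\bar\omega)X$. This gives the required bounds on the data.

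Let $v$ be a Yudovich solution on $[0,T]$. By uniqueness and translation invariance it is independent of $x_3$. Then $(v^1,v^2,0)$ is also a Yudovich solution, so $(v^1,v^2)=\bar v$. The component $\theta=v^3$ solves $\partial_t\theta+\bar v\cdot\nabla\theta=0$, and it is Lipschitz in $(t,x)$ because the vorticity is bounded. Since $\bar v$ is uniformly continuous, mollifying this equation shows that $\theta$ is constant along every trajectory.

In particular $\theta(T,x_1,0)=0$ for all $x_1$. If $\gamma$ starts at $(r_n,r_n)$, then $\theta(T,\gamma(T))=r_n\mu(r_n)$. For large $n$, Lemma \ref{traj} gives
$$
r_n\mu(r_n)\le\|\nabla\theta(T)\|_{L^\infty}\,\gamma_2(T)\le C_0\,r_n^{2-e^{-T}} .
$$
As $\mu$ is nondecreasing, $\mu(r)=O(r^{1-e^{-T}})$. Assertion (1) follows, and so does (2), since $1-e^{-2\alpha}>\alpha$ for $0<\alpha\le\frac12$. \qed

\section{Generalized vortex tubes}\label{gen}

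\subsection{General statement}
For $0<\alpha\le\frac12$, $M>0$ and $\Lambda\ge2$, let $\mathcal Y(\alpha,M,\Lambda)$ be the set of divergence-free fields $v_0\in H^1(D)$ such that
$$
\|v_0\|_{L^2}+\|\omega_0\|_{L^\infty}\le M,\qquad[\omega_0]_\alpha\le\Lambda M^2 .
$$

\begin{Theo}\label{thm2}
There are absolute constants $c,\kappa,C>0$ such that the following holds, with $T$ and $\alpha_t$ given by \eqref{time}. Let $v_0\in\mathcal Y(\alpha,M,\Lambda)$.
\begin{enumerate}
\item For every $\nu\ge0$, the system \eqref{NS} has a unique Yudovich solution $v^\nu$ on $[0,T]$. For $t\in[0,T]$,
$$
\|\omega^\nu(t)\|_{L^\infty}\le2M,\qquad[\omega^\nu(t)]_{\alpha_t}\le C\Lambda M^2,\qquad\|\omega^\nu\cdot\nabla v^\nu(t)\|_{L^\infty}\le\frac{CM^2\log\Lambda}\alpha .
$$
\item If $\omega_0$ also satisfies \eqref{coh0}, then \eqref{coht} holds.
\item Let $v_{0,n}\in\mathcal Y(\alpha,M,\Lambda)$ converge to $v_0$ in $H^1$, and let $0\le\nu_n\to0$. Then the corresponding solutions $v_n$ converge to $v^0$ in $C([0,T];H^1)$, and $\nu_n\int_0^T\|\nabla\omega_n\|_{L^2}^2dt\to0$.
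\end{enumerate}
\end{Theo}

Taking $\nu_n=0$ in (3) gives continuous dependence on the data for the Euler equations.

\subsection{Proof of Theorem \ref{thm1}}
By Lemma \ref{adm}, assumption \eqref{coh0} implies $v_0\in\mathcal Y(\alpha,M,C\Lambda)$ for some $C\ge1$. Since $\log(C\Lambda)\lesssim\log\Lambda$, it suffices to apply Theorem \ref{thm2} and to decrease $c$. \qed

\subsection{Persistence of the regularity along the vorticity}
We shall choose three absolute constants, in this order: $C_1$ large, $\kappa$ large, and $c$ small. We always require $\kappa MT\le\alpha/2$. Set
$$
B(t)=C_1\Lambda M^2e^{\kappa Mt/\alpha}.
$$
On $[0,T]$ we then have $\alpha_t\ge\alpha/2$ and $B(t)\le2C_1\Lambda M^2$. None of the constants $C$ below depends on $\kappa$ or $c$.

\begin{prop}\label{main}
Let $\nu\ge0$ and $v_0\in H^\infty\cap\mathcal Y(\alpha,M,3\Lambda)$. Then the smooth solution exists on $[0,T]$ and satisfies there
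$$
\|\omega(t)\|_{L^\infty}\le2M,\qquad[\omega(t)]_{\alpha_t}\le4B(t).
$$
\end{prop}

\begin{proof}
Let $T'\le T$ be such that $T'<T^\star$ and $\|\omega(t)\|_{L^\infty}\le2M$ on $[0,T']$. On this interval, Lemma \ref{LL} applies with $3M$ in place of $M$. We introduce the barrier
$$
W(t,s,x,y)=B(t)\,s^{\frac{\alpha_t}2-1}\big(12s+|x-y|^2\big)^{\frac12},
$$
and we claim that $|\Psi|<W$ for $t\le T'$. If $C_1$ is large, this holds for $t=0$ by assumption, and for $s\ge1$ by \eqref{triv}.

\smallskip
$\bullet$ \emph{The barrier is a supersolution.} Let $s\le1$, and let $q\ge0$ satisfy $2^{-q}\le\sqrt s<2^{1-q}$. First,
$$
\partial_tW=\kappa M\Big(\frac1\alpha+\frac12\log\frac1s\Big)W .
$$
Next, by \eqref{LL2},
$$
|v(x)\cdot\nabla_xW+v(y)\cdot\nabla_yW|\le\frac{|v(x)-v(y)|\,|x-y|}{12s+|x-y|^2}\,W\lesssim M(q+1)W .
$$
Finally the viscous terms have a favourable sign, because $\alpha_t\le\frac12$:
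$$
\frac{\Delta_xW+\partial_sW}W\le\frac{3+6}{12s+|x-y|^2}+\frac1s\Big(\frac{\alpha_t}2-1\Big)\le\frac1s\Big(\frac{\alpha_t}2-\frac14\Big)\le0 .
$$
As $q+1\lesssim1+\log(1/s)$, we conclude that
\begin{equation}\label{super}
\mathcal LW\ge\Big(\frac\kappa2-C\Big)M\Big(\frac1\alpha+\log\frac1s\Big)W,\qquad0<s\le1 .
\end{equation}

$\bullet$ \emph{First contact.} For $t\le T'$ the function $\Psi$ is bounded, since $v$ is smooth. If $D=\RR^3$, it tends to zero as $|x|\to\infty$, uniformly in the other variables. On the other hand $W\ge B(0)\max(s^{-1/4},|x-y|)$ for $s\le1$. So the set where $|\Psi|\ge W$ is compact. In the periodic case this is understood modulo simultaneous translations of $x$ and $y$ by a period.

Suppose that this set is not empty, and take a point $(t_0,s_0,x_0,y_0)$ in it with $t_0$ minimal. Then $t_0>0$ and $0<s_0<1$. We have $|\Psi|\le W$ for $t\le t_0$, with equality at this point. Let $e$ be the value of $\Psi/|\Psi|$ there. The function $Z=e\cdot\Psi-W$ is nonpositive for $t\le t_0$ and vanishes at the point. Hence, at this point,
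$$
\partial_tZ\ge0,\qquad\nabla_xZ=\nabla_yZ=0,\qquad\partial_sZ=0,\qquad\Delta_xZ\le0 .
$$
It follows that $\mathcal LW\le|\mathcal L\Psi|$ there.

The inequality $|\Psi|\le W$ at time $t_0$ gives $[\omega(t_0)]_{\alpha_{t_0}}\le4B(t_0)$. We apply Lemma \ref{ident} and Lemma \ref{commest} below, with $\beta=\alpha_{t_0}\ge\alpha/2$, $A=4B(t_0)$, and $3M$ in place of $M$. At the point of contact they give
$$
|\mathcal L\Psi|\le CM\Big(\frac1\alpha+\log\frac1{s_0}\Big)W .
$$
This contradicts \eqref{super} if $\kappa$ is large. The claim is proved, and therefore $[\omega(t)]_{\alpha_t}\le4B(t)$ on $[0,T']$.

\smallskip
$\bullet$ \emph{Conclusion.} By \eqref{d4} and Proposition \ref{classical}, for $t\le T'$,
$$
\|\omega(t)\|_{L^\infty}\le M+\frac{CTM^2\log\Lambda}\alpha=(1+Cc)M\le\frac32M,
$$
provided that $c$ is small. By continuity, the bound $2M$ holds for all $t<\min(T,T^\star)$. The continuation criterion then gives $T^\star>T$.
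\end{proof}

\subsection{Persistence of the coherence}

\begin{prop}\label{cohprop}
In the setting of Proposition \ref{main}, let $\EE>0$ and
$$
F(t,x,y)=\omega(t,x)\times\omega(t,y),\qquad\rho=\big(12(\EE+\nu t)+|x-y|^2\big)^{\frac12}.
$$
If $|F|\le\Lambda M^2\rho^\alpha$ at $t=0$, then $|F|\le B(t)\rho^{\alpha_t}$ on $[0,T]$.
\end{prop}

\begin{proof}
Set $V=B(t)\rho^{\alpha_t}$ and
$$
\mathcal L'=\partial_t+v(t,x)\cdot\nabla_x+v(t,y)\cdot\nabla_y-\nu\Delta_x-\nu\Delta_y .
$$
We have $|F|<V$ for $t=0$, and also where $\rho\ge1$, since $|F|\le4M^2$. The function $V$ is bounded below by a positive constant. As in the previous proof, if the inequality $|F|<V$ fails, there is a first point of contact. At this point $\rho<1$, $|F|=V$ and $\mathcal L'V\le|\mathcal L'F|$. Let $q$ satisfy $2^{-q}\le\rho<2^{1-q}$ there.

We have $\nu(\Delta_x+\Delta_y)\rho^{\alpha_t}\le6\nu\alpha_t\rho^{\alpha_t-2}$, and this is exactly the term produced by the time dependence of $\rho$. Using \eqref{LL2} for the transport terms, we get
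\begin{equation}\label{super2}
\mathcal L'V\ge(\kappa-C)M\Big(\frac1\alpha+\log\frac1\rho\Big)V .
\end{equation}
On the other hand, \eqref{vort} gives $\mathcal L'F=\sigma(x)\times\omega(y)+\omega(x)\times\sigma(y)$. Let $P$ be the trace-free matrix defined by $P\xi=\xi\cdot\nabla S_qv(x)$. Then $S_qw_x(x)=P\omega(x)$ and $S_qw_y(x)=P\omega(y)$. By \eqref{d2}, \eqref{d3} and Proposition \ref{main},
$$
|\sigma(x)-P\omega(x)|+|\sigma(y)-P\omega(y)|\lesssim\alpha^{-1}V .
$$
For a trace-free matrix, $P\xi\times\xi'+\xi\times P\xi'=-P^{T}(\xi\times\xi')$. Together with \eqref{LL1}, this yields
$$
|\mathcal L'F|\lesssim M(q+1)|F|+\alpha^{-1}MV\lesssim M\Big(\frac1\alpha+\log\frac1\rho\Big)V .
$$
This contradicts \eqref{super2} if $\kappa$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\

\smallskip
$\bullet$ \emph{Smoothing and existence.}
Fix $\nu\ge0$ and set $v_{0,\EE}=e^{\EE\Delta}v_0$. By Lemma \ref{adm}, $v_{0,\EE}\in H^\infty\cap\mathcal Y(\alpha,M,3\Lambda)$. Proposition \ref{main} gives smooth solutions $v_\EE$ on $[0,T]$ with $\|\omega_\EE\|_{L^\infty}\le2M$. They are bounded in $L^\infty_tH^1$ by Proposition \ref{enst}. By Proposition \ref{stab} they converge in $C([0,T];L^2)$ as $\EE\to0$, and the limit $v$ is a Yudovich solution.

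Fix $t$. Then $\omega_\EE(t)\to\omega(t)$ weakly-$\star$ in $L^\infty$, and $\nabla e^{s\Delta}\omega_\EE(t,y)\to\nabla e^{s\Delta}\omega(t,y)$ for every $(s,y)$. So for each $(s,y)$ the inequality \eqref{class}, with exponent $\alpha_t$ and $A=4B(t)$, passes to the limit for a.e. $x$. Using a countable dense set of pairs $(s,y)$ and continuity, we obtain $[\omega(t)]_{\alpha_t}\le4B(t)$. The bound on $\omega\cdot\nabla v$ follows from \eqref{d4}.

\smallskip
$\bullet$ \emph{Uniqueness.}
This is contained in Proposition \ref{stab}. The proof of (1) is complete.

\smallskip
$\bullet$ \emph{Coherence.}
If \eqref{coh0} holds, Jensen's inequality gives
$$
|\omega_{0,\EE}(x)\times\omega_{0,\EE}(y)|\le\Lambda M^2\big(12\EE+|x-y|^2\big)^{\alpha/2},
$$
so Proposition \ref{cohprop} applies to $v_\EE$. Testing against products of a function of $x$ and a function of $y$, we see that $\omega_\EE(t,x)\times\omega_\EE(t,y)$ converges to $\omega(t,x)\times\omega(t,y)$ weakly-$\star$ in $L^\infty(\RR^6)$. This proves (2).

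\smallskip
$\bullet$ \emph{Strong convergence.}
Write $v=v^0$ and $\theta_n=\omega_n-\omega$. By Propositions \ref{enst} and \ref{stab}, $v_n$ is bounded in $L^\infty_tH^1$ and converges to $v$ in $C([0,T];L^2)$. Consequently
\begin{equation}\label{weak}
\sup_{t\le T}\Big|\int_D\theta_n(t)\cdot g(t)\,dx\Big|\to0\qquad\hbox{for every }g\in C([0,T];L^2).
\end{equation}
Set
$$
d_n(t)=\|\theta_n(t)\|_{L^2}^2+2\nu_n\int_0^t\|\nabla\omega_n\|_{L^2}^2d\tau .
$$
Subtracting the identities \eqref{bal} for $v_n$ and $v$, and using \eqref{weak} with $g=\omega$, we find
$$
d_n(t)=2\int_0^t\!\!\int_D(\omega_n\cdot\sigma_n-\omega\cdot\sigma)\,dx\,d\tau+o(1),
$$
uniformly in $t$.

Fix $q\ge0$ and write $\sigma=\omega\cdot\nabla S_qv+R$. By \eqref{d3}, $|R|\le C_02^{-q\alpha/2}$. We also have $|R|\le|\omega|\,|\nabla(v-S_qv)|$. Taking the geometric mean of these bounds gives
$$
\int_D|\omega|\,|R|\,dx\le C_02^{-q\alpha/4}\|\omega\|_{L^2}^{3/2}\|\nabla v\|_{L^2}^{1/2}\le C_02^{-q\alpha/4}.
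$$
The same estimate holds for $v_n$, uniformly in $n$. For the low frequencies, $\nabla S_qv_n\to\nabla S_qv$ in $C([0,T];L^\infty)$. Using \eqref{weak} for the cross terms, we obtain
$$
\int_D\Big(\omega_n\cdot(\omega_n\cdot\nabla S_qv_n)-\omega\cdot(\omega\cdot\nabla S_qv)\Big)dx=\int_D\theta_n\cdot(\theta_n\cdot\nabla S_qv)\,dx+o(1).
$$
By \eqref{LL1}, it follows that
$$
d_n(t)\le CM(q+1)\int_0^td_n(\tau)d\tau+C_02^{-q\alpha/4}+o(1).
$$
Gronwall's lemma gives
$$
\limsup_{n\to\infty}\,\sup_{t\le T}d_n(t)\le C_0\,e^{CMT(q+1)}\,2^{-q\alpha/4}.
$$
If $c$ is small, then $CMT\le\alpha/8<(\alpha\log2)/4$, and the right-hand side tends to zero as $q\to\infty$. This proves (3). \qed

\section{Commutator estimates}\label{comm}

It remains to estimate the right-hand side of \eqref{master}. We write it as an integral of increments, as in \cite{CET}. The field $w_x$ is small only near $x$. Elsewhere its high frequencies must be balanced against the regularity of $v$.

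\begin{lem}\label{commest}
Let $v\in H^\infty$ satisfy the assumptions of Lemma \ref{depl}. Let $0<s\le1$, let $q\ge0$ satisfy $2^{-q}\le\sqrt s<2^{1-q}$, and set $\xi=S_qw_x(x)$. Then for all $x,y$,
\begin{multline*}
\big|(\sigma(x)-\xi)\cdot\nabla e^{s\Delta}\omega(y)\big|+\big|\mathcal B_s\big(v-v(y),w_x-\xi\big)(y)\big|\\
\lesssim MA\Big(\frac1\beta+\log\frac1s\Big)s^{\frac\beta2-1}\big(s+|x-y|^2\big)^{\frac12}.
\end{multline*}
\end{lem}

\begin{proof}
Set $\rho=2^{-q}+|x-y|$ and $E=MA\,2^{q(2-\beta)}\rho$. It suffices to bound both terms by $C(q+\beta^{-1})E$. For the first one, \eqref{d3} and $\rho\ge2^{-q}$ give
$$
|(\sigma(x)-\xi)\cdot\nabla e^{s\Delta}\omega(y)|\lesssim\beta^{-1}A2^{-q\beta}M2^q\le\beta^{-1}E .
$$

For the second one, we write
$$
\mathcal B_s(f,g)(y)=\int\Gamma(y-z)\big(f(z),g(z)\big)dz,
$$
where $\Gamma$ takes values in bilinear maps and its coefficients are linear combinations of second derivatives of $G_s$. With $m(z)=1+2^q|z-y|$ we have
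\begin{equation}\label{ker}
\int|\nabla^k\Gamma(y-z)|\,m(z)^2dz\lesssim2^{q(2+k)},\qquad k=0,1,2 .
\end{equation}
Note that $2^{-q}+|z-x|\le\rho\,m(z)$. Hence \eqref{LL2}, \eqref{d2} and \eqref{d1} give, for $j\ge q$,
\begin{align}
|v(z)-v(y)|&\lesssim M(q+1)2^{-q}m(z),\label{c1}\\
|S_qw_x(z)-\xi|&\lesssim A2^{q(1-\beta)}\rho\,m(z),\label{c2}\\
|\Delta_jw_x(z)|+2^{2j}|\Delta^{-1}\Delta_jw_x(z)|&\lesssim A2^{j(1-\beta)}\rho\,m(z).\label{c3}
\end{align}
Since $v$ is smooth, the dyadic series of $w_x$ converges uniformly. We may therefore write the second term as $\mathrm I+\sum_{j\ge q}(\mathrm{II}_j+\mathrm{III}_j)$, where
\begin{align*}
\mathrm I&=\mathcal B_s\big(v-v(y),\,S_qw_x-\xi\big)(y),\\
\mathrm{II}_j&=\mathcal B_s\big(v-S_jv,\,\Delta_jw_x\big)(y),\\
\mathrm{III}_j&=\mathcal B_s\big(S_jv-v(y),\,\Delta_jw_x\big)(y).
\end{align*}
By \eqref{ker}, \eqref{c1} and \eqref{c2},
$$
|\mathrm I|\lesssim2^{2q}\cdot M(q+1)2^{-q}\cdot A2^{q(1-\beta)}\rho=(q+1)E .
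$$
By \eqref{ker}, \eqref{LL1} and \eqref{c3},
$$
|\mathrm{II}_j|\lesssim2^{2q}\cdot M2^{-j}\cdot A2^{j(1-\beta)}\rho=2^{-(j-q)\beta}E .
$$
In $\mathrm{III}_j$ we write $\Delta_jw_x=\Delta(\Delta^{-1}\Delta_jw_x)$ and integrate by parts twice. By \eqref{LL1} and \eqref{c1}, the function $f=S_jv-v(y)$ satisfies
$$
|f(z)|\lesssim M(q+1)2^{-q}m(z),\qquad|\nabla f|\lesssim M(j+1),\qquad|\nabla^2f|\lesssim M2^j .
$$
Using \eqref{ker} and \eqref{c3}, we obtain
\begin{align*}
|\mathrm{III}_j|&\lesssim M\Big(2^{4q}(q+1)2^{-q}+2^{3q}(j+1)+2^{2q}2^j\Big)A2^{-j(1+\beta)}\rho\\
&\lesssim\Big((j+1)2^{-(j-q)}+2^{-(j-q)\beta}\Big)E .
\end{align*}
Finally, $\sum_{j\ge q}(j+1)2^{-(j-q)}\lesssim q+1$ and $\sum_{j\ge q}2^{-(j-q)\beta}\lesssim\beta^{-1}$. Adding the three contributions proves the lemma.
\end{proof}

\end{document}
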